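\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}

\theoremstyle{definition}
\newtheorem{Def}{Definition}

\numberwithin{equation}{section}
\newcommand{\PS}[1]{{\mathbb P}^{#1}}
\newcommand{\znums}{{\mathbf Z}}
\newcommand{\qnums}{{\mathbf Q}}
\newcommand{\mA}{{\mathcal A}}
\newcommand{\mE}{{\mathcal E}}
\newcommand{\mH}{{\mathcal H}}
\newcommand{\mK}{{\mathcal K}}
\newcommand{\mO}{{\mathcal O}}
\newcommand{\mQ}{{\mathcal Q}}
\newcommand{\mT}{{\mathcal T}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\OG}{\operatorname{OG}}

\begin{document}

\title[The Stable Range for Maps to Flag Manifolds]{The Stable Range
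For Holomorphic Maps \\ From A Riemann Surface To A Flag Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\begin{abstract}
We study the range in which the holomorphic maps of degree $k$ from a
compact Riemann surface of genus $g$ to a flag manifold $G/P$ have the
homology of the continuous maps. The range is bounded below by the
codimension of a locus of jumping curves. For every Grassmannian other
than a projective space, the range is shown to be $2k+O(g+1)$. The optimal
slope is also found, in every genus, for the even quadrics, the orthogonal
Grassmannians of type $D$, and seven exceptional varieties.
\end{abstract}

\section{Introduction} \label{S:intro}

Let $C$ be a compact Riemann surface of genus $g$ and let $X=G/P$ be a flag
manifold. A map $C\to X$ has a degree $k=(k_i)$, with one entry for each
generator of the Picard group. Let $\Hol_k\subset\Map_k$ be the spaces of
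holomorphic and of continuous maps of degree $k$, and set
$$
s(k)=\inf\{\,j \mid H_j(\Map_k,\Hol_k;\znums)\neq 0\,\}.
$$
Segal proved \cite{Segal} that for $X=\PS{n}$ the two spaces have the same
homology up to dimension $(2n-1)(k-2g)$, and he conjectured a similar
statement for flag manifolds. Kirwan \cite{Kirwan} showed that $s(k)$ tends
to infinity when $X$ is a Grassmannian. For $g=0$, Mann and Milgram
\cite{MM} computed the homology of the spaces of based maps to a
Grassmannian. Boyer, Hurtubise, Mann and Milgram \cite{BHMM} treated all
$G/P$ in genus zero, with a range that is linear in $\min k_i$ and has
slope at most $1/2$. Hurtubise \cite{Hurtubise} extended their method to
every genus. Determining the range is a well known problem
(see \cite{Guest}). In positive genus, as far as we know, the true rate of
growth of $s(k)$ has been found only for projective spaces
\cite{Segal,KM}.

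In this paper we attach to $X$ explicit numbers $a_i\geq1$, read off from
the root system, and prove that
\begin{equation} \label{E:intro1}
s(k)\geq \min_i a_ik_i-c\,(g+1)
\end{equation}
for every $C$, where $c$ depends only on $G$ (Theorem~\ref{Thm:range}).
The theorem also applies to sections of a nontrivial $X$-bundle. We then
show that the slope is the correct one for many $X$ of Picard number one:
\begin{equation} \label{E:intro2}
ak-c\,(g+1)\leq s(k)\leq a(k+1)
\end{equation}
(Theorem~\ref{Thm:sharp}). This holds for every such $X$ of type $A$ or $D$
other than a projective space, and for seven varieties of type $E$. The
slope $a$ is $2$ for Grassmannians, $4$ for spinor varieties, $n-2$ for a
quadric of even dimension $n$, $6$ for the Cayley plane, and $8$ for the
Freudenthal variety. We do not determine the additive constant. For the
remaining $X$ we do not claim that (\ref{E:intro1}) has the best slope. For
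$\PS{n}$ with $n\geq2$ it does not.

The proof varies the holomorphic structure on the trivial $G$-bundle. The
pairs consisting of such a structure and a holomorphic section of the
associated $X$-bundle form a space homotopy equivalent to $\Map_k$. This
space maps to a contractible space, and $\Hol_k$ is one of the fibers. The
map fails to be a submersion at the jumping curves, those along which the
vertical tangent bundle has nonzero $H^1$. In Section~\ref{S:jumping} we
bound the dimension of the jumping curves by degenerating to Schubert
cells. In Section~\ref{S:varying} we turn this bound into
(\ref{E:intro1}) by stratified Morse theory. A very unstable bundle has
many jumping curves, but the excess is paid for by the codimension of its
Harder--Narasimhan stratum. Section~\ref{S:unstable} constructs a
cohomology class on $\Map_k$ that vanishes on $\Hol_k$, and
Section~\ref{S:examples} compares the two bounds.

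Several ingredients are borrowed. The space of holomorphic structures is
used as in Atiyah and Bott \cite{AB}. The compactification is Drinfeld's
(see \cite{BG}). Laumon \cite{Laumon} observed that the critical covectors
of such a map are nilpotent Higgs fields. Bounding vanishing cycles by the
dimension of the critical set goes back to Kato and Matsumoto \cite{KaMa}.
For general Fano fibrations, Lehmann, Riedl and Tanimoto \cite{LRT} showed
that non-free sections are governed by special subvarieties. Here those
subvarieties can be written down. We do not use the earlier stability
theorems. Extensions of Segal's theorem in other directions can be found in
\cite{BHM}, \cite{Aumonier} and \cite{RC}.

\section{Preliminaries} \label{S:pre}

Let $G$ be a simply connected simple complex group, with maximal torus,
Borel subgroup and proper parabolic subgroup $T\subset B\subset P$. Let $L$
be the Levi factor of $P$, $w_L$ the longest element of its Weyl group, and
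$\Phi_P$ the set of roots of the nilradical $\fu$ of $\fp$. Let $I$ index
the simple roots $\alpha_i$ that are not roots of $L$. For $i\in I$, let
$V_i$ be the representation with fundamental highest weight $\omega_i$.
Then $X\subset\prod_{i\in I}{\mathbb P}(V_i)$, and the degree $k_i$ is
measured by $\mO(\omega_i)$. The symbol $O(g+1)$ denotes a quantity whose
absolute value is at most $c(g+1)$, with $c$ depending only on $G$.

For a positive root $\beta$, let $h(\beta)$ be the height of the coroot
$\beta^\vee$, and set $d_i(\beta)=\langle\omega_i,\beta^\vee\rangle$. Write
$$
c_1(X)=\sum_{\beta\in\Phi_P}\beta=\sum_{i\in I}b_i\omega_i,\qquad
v(k)=\sum_i b_ik_i+(1-g)\dim X .
$$
We have $b_i=2-\langle2\rho_L,\alpha_i^\vee\rangle\geq2$, and $b_i$ does not
decrease if $P$ is replaced by the maximal parabolic subgroup $P_i$. Since
$c_1(X)=\rho+w_L\rho$,
\begin{equation} \label{E:pre1}
\sum_i b_id_i(\beta)=h(\beta)+h(w_L\beta),\qquad d_i(w_L\beta)=d_i(\beta)
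\qquad(\beta\in\Phi_P,\ i\in I).
\end{equation}

\begin{Def} \label{Def:slope}
A long root $\gamma\in\Phi_P$ is called minimal if $(\gamma,\alpha_j)\leq0$
for all $j\notin I$. For $i\in I$, let $a_i$ be the least of $b_i-1$ and
the numbers
$$
\frac{h(\beta)-1}{d_i(\beta)} .
$$
Here $\beta$ runs over the roots with $d_i(\beta)>0$ such that
$(\beta,\gamma)\leq0$ for some minimal $\gamma$ with $(\gamma,\alpha_i)>0$.
Set $r(k)=\min_{i\in I}a_ik_i$.
\end{Def}

\noindent Such a $\beta$ is different from $\alpha_i$, so
$h(\beta)>d_i(\beta)$. Hence $a_i\geq1$.

Let $w$ be the shortest element of its coset modulo the Weyl group of $L$,
and let $Z_w$ be a Bott--Samelson variety for $w$. It is a smooth
$B$-equivariant compactification of the cell $BwP/P$, and it maps to $X$.
Its boundary divisors $D_\beta$ form a basis of its Picard group and are
indexed by
$$
\Phi_w=\{\beta>0\mid w\beta<0\}\subset\Phi_P .
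$$
We have (\cite{Demazure}, \cite[Sec.~2.2]{BK})
\begin{equation} \label{E:pre2}
\mO(\omega_i)\sim\sum_{\beta\in\Phi_w}d_i(\beta)D_\beta,\qquad
-K_{Z_w}\sim\sum_{\beta\in\Phi_w}(h(\beta)+1)D_\beta .
\end{equation}

For a principal $G$-bundle $E$ on $C$, let $\iota(E)\geq0$ be the largest
degree of a subbundle of $\ad E$. It is zero for the trivial bundle. A
generically generated vector bundle has $h^0\leq\deg+\operatorname{rank}$,
so Riemann--Roch gives
\begin{equation} \label{E:pre3}
h^1(\ad E)\leq\iota(E)+O(g+1).
\end{equation}
A holomorphic family $\mE$ of $G$-bundles, parameterized by a complex
manifold $S$, is called complete if all the Kodaira--Spencer maps
$\kappa\colon T_sS\to H^1(\ad E_s)$ are onto. In a complete family, the
Harder--Narasimhan stratum of type $\lambda$ has codimension
$\sum(\langle\delta,\lambda\rangle+g-1)$, summed over the roots with
$\langle\delta,\lambda\rangle>0$ \cite[Sec.~10]{AB}. The stratum through
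$s$ therefore has
\begin{equation} \label{E:pre4}
\text{codimension}\ \geq\ \iota(E_s)-\dim G .
\end{equation}

Fix a coefficient field $\Lambda$. On a complex analytic space, let
$D^{\geq m}$ be the constructible complexes whose perverse cohomology
vanishes below degree $m$. For a holomorphic function $u$, let
$\phi_uF=(R\Gamma_{\operatorname{Re}u\geq0}F)|_{u=0}$ be the vanishing
cycles. This functor commutes with proper direct image. We use the
following facts (\cite[Ch.~X]{KS}, \cite{Schurmann}).

\begin{enumerate}
\item[(a)] On an $m$-dimensional complex manifold, $\Lambda\in D^{\geq m}$.
Direct image from a Zariski open subset preserves $D^{\geq m}$, and so does
$\phi_u$.
\item[(b)] Restriction to the zero set of $e$ holomorphic functions sends
$D^{\geq m}$ into $D^{\geq m-e}$.
\item[(c)] If $F\in D^{\geq m}$ has support of dimension at most $d$, then
its hypercohomology vanishes below degree $m-d$.
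\end{enumerate}

We also use stratified Morse theory for a complex $\mK$ that is
constructible for a complex Whitney stratification of a manifold
(\cite[Part~II, 6.A]{GM}, \cite[Ch.~5]{Schurmann}). Each connected stratum
$S'$ has a normal Morse complex $N(S')$. When a proper stratified Morse
function passes a critical point of index $\lambda$ on $S'$, the relative
cohomology is that of $N(S')[-\lambda]$. In particular, let $u$ be
holomorphic with $u(s)=0$, and suppose that $\operatorname{Re}u$ has a
stratified Morse critical point at $s\in S'$. Then
\begin{equation} \label{E:pre5}
(\phi_u\mK)_s\cong N(S')[-\dim S'] .
\end{equation}

\section{Jumping Curves} \label{S:jumping}

A section $\sigma$ of $E/P\to C$ defines subbundles
$\fu_\sigma\subset\fp_\sigma\subset\ad E$. The vertical tangent bundle along
$\sigma$ is $T_\sigma=\ad E/\fp_\sigma\cong\fu_\sigma^*$.

\begin{Def}
The section $\sigma$ is a jumping curve if $H^1(C;T_\sigma)\neq0$.
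\end{Def}

\noindent By Serre duality, this means that some nonzero
$\theta\in H^0(\ad E\otimes K_C)$ takes its values in
$\fu_\sigma\otimes K_C$.

A quasi-section of degree $k$ is a collection of invertible subsheaves
$M_i\subset E(V_i)$, of degrees $-k_i$, that satisfy the multihomogeneous
equations of $X$. The quasi-sections form a projective scheme $Q_k(E)$.
Saturating the $M_i$ gives a section $\sigma$ and effective defect divisors
$\Delta_i$, and these data determine the quasi-section. The sections of
degree $k$ form the open set $\Hol_k(E)$ on which the defect is zero.

Let $\theta$ be a nonzero section of $\ad E$ twisted by a line bundle. Let
$Q_k(E,\theta)\subset Q_k(E)$ be the locus where $\theta$ lies in
$\fu_\sigma$. The condition $\theta\in\fu_x$ on $\fg\times X$ is given by a
$G$-stable system of multihomogeneous equations. So $Q_k(E,\theta)$ is
closed, also when $(E,\theta)$ moves in a family. By properness, its
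dimension cannot drop when $(E,\theta)$ is specialized with $\theta$
remaining nonzero.

\begin{Thm} \label{Thm:jumping}
For every $G$-bundle $E$, every nonzero $\theta\in H^0(\ad E\otimes K_C)$,
and every $k$,
$$
\dim Q_k(E,\theta)\leq v(k)-r(k)+\iota(E)+O(g+1).
$$
\end{Thm}

\begin{proof}
We first reduce to a $T$-bundle and a long root vector. Following Harder
\cite{Harder}, choose a reduction of $E$ to $B$ that maximizes
$\sum_{\delta>0}\deg\delta$. Here $\deg\delta$ is the degree of the line
bundle associated with the root $\delta$. This sum is the degree of a
subbundle of $\ad E$, so it is at most $\iota(E)$.

For a simple root $\alpha$, the reduction is a section of self-intersection
$-\deg\alpha$ in the ruled surface attached to the minimal parabolic
subgroup of $\alpha$. A section of smaller self-intersection would increase
the sum. Every ruled surface over $C$ has a section of self-intersection at
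most $g$ \cite{Nagata}, so $\deg\alpha\geq-g$. It follows that
\begin{equation} \label{E:j1}
\sum_{\delta>0}|\deg\delta|\leq\iota(E)+O(g+1).
\end{equation}

A regular dominant cocharacter degenerates $E$ to the bundle $E_0$ induced
from the associated $T$-bundle. After multiplication by a power of the
parameter, $\theta$ has a nonzero limit. The torus $T$ acts on $E_0$ by
automorphisms, so we can specialize this limit further to a weight vector.
If its weight is zero, it is generically semisimple and nonzero, and
$Q_k(E,\theta)$ is empty. So assume that $E=E_0$ and that $\theta$ is a
weight vector for a root $\tau$. Then $\deg\tau\geq2-2g$.

Suppose that $\tau$ is short. It lies in a subsystem of type $B_2$ or
$G_2$. Hence there are roots $\delta_1,\delta_2$ such that each
$\tau+\delta_j$ is a long root and $\delta_1+\delta_2\in\{0,\tau\}$. One of
them, say $\delta$, has $\deg\delta\geq-g$. Its line bundle has a nonzero
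section with a pole of order at most $2g$ at a chosen point $z$. The
exponential $\epsilon$ of this section is an automorphism of $E_0$ away
from $z$, and on each $E_0(V_i)$ it has a pole of order at most some
$m=O(g+1)$. Therefore $M_i\mapsto\epsilon M_i(-mz)$ injects
$Q_k(E_0,\theta)$ into $Q_{k'}(E_0,\operatorname{Ad}(\epsilon)\theta)$,
where $k_i'=k_i+m$. The component of $\operatorname{Ad}(\epsilon)\theta$ of
weight $\tau+\delta$ is nonzero. Its extreme component along the
$\delta$-string is this one, since $\tau+2\delta$ is not a root. We
specialize to it using $T$. Replacing $k$ by $k'$ changes $v(k)-r(k)$ by
$O(g+1)$, so we may assume that $\tau$ is long.

The left side of (\ref{E:j1}) is invariant under the Weyl group. We may
therefore assume that $\tau$ is the highest root. The locus of $x\in X$ with
$\fg_\tau\subset\fu_x$ is then $B$-stable. It is the union of the cells
$BwP/P$ with $w^{-1}\tau\in\Phi_P$.

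Fix such a $w$, shortest in its coset. Consider the quasi-sections whose
saturation $\sigma$ lies generically in the corresponding bundle of cells.
Such a $\sigma$ lifts to a section $\tilde\sigma$ of the bundle with fiber
$Z_w$. Let $n_\beta\geq0$ be its intersection number with $D_\beta$, and let
$e_i=\deg\Delta_i$. For a weight $\mu$, set $m_\mu=-\deg w\mu$. Along the
fixed section $wP$, the bundle $\mO(\omega_i)$ has degree $m_{\omega_i}$,
and the vertical tangent bundle is a sum of line bundles $L_\beta$ of
degrees $m_\beta$, for $\beta\in\Phi_P$. The extremal section of
$\mO(\omega_i)$ that has no zero on the cell has the first divisor in
(\ref{E:pre2}). Hence
\begin{equation} \label{E:j2}
k_i=m_{\omega_i}+\sum_{\beta\in\Phi_w}n_\beta d_i(\beta)+e_i .
\end{equation}

The roots $-w\beta$, for $\beta\in\Phi_w$, are positive. Their vector fields
are regular on $Z_w$ and form a frame on the open cell. They give an
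injection
$$
\bigoplus_{\beta\in\Phi_w}L_\beta\longrightarrow\tilde\sigma^*T_{Z_w},
$$
whose cokernel has length $\sum n_\beta(h(\beta)+1)$ by (\ref{E:pre2}). This
bounds $h^0(\tilde\sigma^*T_{Z_w})$. So the quasi-sections with given $w$,
$n_\beta$ and $e_i$ form a set whose dimension $d$ satisfies
$$
d\leq\dim X+\sum_{\beta\in\Phi_P}m_\beta^+
+\sum_{\beta\in\Phi_w}n_\beta(h(\beta)+1)+\sum_ie_i,
$$
where $m^+=\max(m,0)$.

By (\ref{E:j2}) and (\ref{E:pre1}),
$$
\sum_ib_ik_i=\sum_{\beta\in\Phi_P}m_\beta
+\sum_{\beta\in\Phi_w}n_\beta\big(h(\beta)+h(w_L\beta)\big)+\sum_ib_ie_i .
$$
Also $\sum_{\beta\in\Phi_P}|m_\beta|\leq\iota(E)+O(g+1)$ by (\ref{E:j1}).
Since $m+|m|-m^+=m^+$, we obtain
\begin{multline} \label{E:j3}
v(k)+\iota(E)-d+O(g+1)\\
\geq\sum_{\beta\in\Phi_P}m_\beta^+
+\sum_{\beta\in\Phi_w}n_\beta\big(h(w_L\beta)-1\big)+\sum_j(b_j-1)e_j .
\end{multline}

Set $\gamma=w_Lw^{-1}\tau$, a long root in $\Phi_P$. For $j\notin I$ we have
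$(w^{-1}\tau,\alpha_j)=(\tau,w\alpha_j)\geq0$, because $w\alpha_j>0$ and
$\tau$ is dominant. Thus $\gamma$ is minimal. Since $\gamma$ is positive,
there is an $i\in I$ with $(\gamma,\alpha_i)>0$. For $\beta\in\Phi_w$,
$$
(w_L\beta,\gamma)=(w\beta,\tau)\leq0,
$$
and so $h(w_L\beta)-1\geq a_id_i(\beta)$ by Definition~\ref{Def:slope}.

The sum of the roots with $d_i(\beta)>0$ is $c_1(G/P_i)=b\,\omega_i$, where
$b\geq b_i>a_i$. Therefore
$$
\sum_{\beta\in\Phi_P}m_\beta^+\geq b\,m_{\omega_i}^+\geq a_im_{\omega_i}.
$$
Finally, $\sum_j(b_j-1)e_j\geq a_ie_i$. By (\ref{E:j2}), the right side of
(\ref{E:j3}) is at least $a_ik_i\geq r(k)$.
\end{proof}

\section{Varying the Bundle} \label{S:varying}

Let $\mE$ be a complete family over a connected manifold $S$, and fix $k$.
Let $q\colon\mQ\to S$ be the proper family of quasi-sections, and let
$j\colon\mH\hookrightarrow\mQ$ be the open set of sections. The composite
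$T_sS\to H^1(\ad E_s)\to H^1(T_\sigma)$ is onto. So $\mH$ is a manifold of
dimension $\dim S+v(k)$. Set
$$
F=Rj_*\Lambda\in D^{\geq\dim S+v(k)},\qquad \mK=Rq_*F .
$$
We first show that the boundary of $\mQ$ creates no critical points other
than those whose saturation is a jumping curve.

\begin{Prop} \label{Prop:product}
Let $y\in\mQ$ lie over $s$ and have saturation $\sigma$. Let
$N_\sigma$ be the kernel of $T_sS\to H^1(T_\sigma)$. Let
$u=(u_1,\dots,u_e)$ be holomorphic functions near $s$ whose differentials
are independent on $N_\sigma$. Then, near $y$, the pair $(\mQ,\mH)$ is a
product with a polydisc, and $u\circ q$ is the projection to the polydisc.
\end{Prop}

\begin{proof}
Let $\xi\in N_\sigma$. We construct a vector field near $y$ that maps to
$\xi$ at $y$ and preserves the universal defect subscheme of $\mQ\times C$.

Choose a point $z\in C$ outside the defect of $y$. The class $\kappa(\xi)$
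lifts to $H^1(\fp_\sigma)$. Since $C\smallsetminus z$ is affine, the lift is
represented by a local section of $\fp_\sigma$ with a pole at $z$. Let $W$
be a small Stein neighborhood of $y$, and let $U$ be a small disc about $z$.
The universal quasi-section has no defect on $W\times U$. So our polar part
extends to a section $\eta$ of the universal bundle $\fp$ on $W\times U$,
with a pole along $W\times z$.

The class of $\eta$ is a section over $W$ of the sheaf
$R^1\mathrm{pr}_*\ad\mE$. This sheaf commutes with base change and is a
quotient of $q^*T_S$. Hence the class lifts to a section $\xi_W$ of
$q^*T_S$ with $\xi_W(y)=\xi$. Regard $\xi_W$ as a morphism
$W[\varepsilon]\to S$, where $\varepsilon^2=0$. The pullback of $\mE$ by this
morphism is obtained from the constant deformation by regluing over
$W\times(U\smallsetminus z)$ with $1+\varepsilon\eta$.

Now $\eta$ preserves the lines $M_i$. So the constant deformations of the
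$M_i$ glue to a quasi-section of the reglued bundle. This is a morphism
$W[\varepsilon]\to\mQ$, that is, a vector field lifting $\xi_W$. The
deformation is constant away from $z$, so the field preserves the ideal of
the defect.

Taking $\mO_W$-linear combinations, we obtain such fields
$\xi_1,\dots,\xi_e$ with $\xi_l(u_{l'}\circ q)=\delta_{ll'}$. Their flows
preserve $\mH$. Composing the flows gives the product structure
(see \cite[Ch.~2]{Fischer}).
\end{proof}

By Serre duality, the annihilator of $N_\sigma$ in $T_s^*S$ is the image of
$H^0(\fu_\sigma\otimes K_C)$ under the injection
$$
\kappa^*\colon H^0(\ad E_s\otimes K_C)\to T_s^*S .
$$

\begin{Prop} \label{Prop:constant}
There is an integer $R=r(k)+O(g+1)$, independent of the complete family,
such that the cohomology sheaves of $\mK$ are locally constant in degrees
at most $R-2$.
\end{Prop}

\begin{proof}
Choose Whitney stratifications of $(\mQ,\mH)$ and of $S$ such that $q$ maps
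each stratum submersively onto a stratum. We may assume that the
stratification of $S$ refines the Harder--Narasimhan stratification. Let
$S'$ be a stratum of codimension $e>0$, and choose $s\in S'$ and $u$ as in
(\ref{E:pre5}). Then $du_s\neq0$.

The point $s$ is an isolated stratified critical point of $u$. After
shrinking $S$, the complex $\phi_{u\circ q}F$ is therefore supported on
$q^{-1}(s)$. By Proposition~\ref{Prop:product}, it vanishes at $y$ unless
$du_s$ annihilates $N_\sigma$. So either it is zero, or $du_s=\kappa^*\theta$
for a unique $\theta\neq0$ and its support lies in $Q_k(E_s,\theta)$.

Apply (a), (c) and proper base change. They show that $(\phi_u\mK)_s$ has no
cohomology below degree $\dim S+v(k)-\dim Q_k(E_s,\theta)$. By
(\ref{E:pre5}), $N(S')$ has none below degree
$$
e+v(k)-\dim Q_k(E_s,\theta)\ \geq\ r(k)+e-\iota(E_s)+O(g+1),
$$
where the inequality is Theorem~\ref{Thm:jumping}. By (\ref{E:pre4}),
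$e-\iota(E_s)\geq-\dim G$. So there is an $R$ as in the statement such that
$N(S')$ has no cohomology below degree $R$ whenever $S'$ is not open.

Let $U\subset S$ be an open coordinate ball and let $t\in U$. Choose a proper
function $\psi\geq0$ on $U$ that equals the squared distance from $t$ near
$t$ and has no other critical point. For small $\varepsilon>0$, the cohomology of
$\mK$ on $\{\psi\leq\varepsilon\}$ is that of the stalk $\mK_t$. Outside this
set, perturb $\psi$ to a stratified Morse function whose differential on $U$
still has no zero. All its critical points there lie on strata of positive
codimension. Passing one of them changes nothing below degree $R$ in
relative cohomology. Hence
$$
H^l(U;\mK)\longrightarrow H^l(\mK_t)
$$
is an isomorphism for all $l\leq R-2$ and all $t\in U$.
\end{proof}

The map $\mH\to S$ is not proper, so we must still compare the stalks of
$\mK$ with the cohomology of the fibers.

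\begin{Prop} \label{Prop:fiber}
Let $E=E_s$. The restriction $H^l(\mK_s)\to H^l(\Hol_k(E);\Lambda)$ is an
isomorphism for $l\leq r(k)-2\iota(E)-c(g+1)$, where $c$ depends only on
$G$.
\end{Prop}

\begin{proof}
Let $j_0\colon\Hol_k(E)\hookrightarrow Q_k(E)$ be the inclusion. The
restriction is induced by a morphism
$$
F|_{Q_k(E)}\longrightarrow Rj_{0*}\Lambda .
$$
The fiber over $s$ is cut out by $\dim S$ equations. So both complexes lie
in $D^{\geq v(k)}$, by (a) and (b), and the cone lies in $D^{\geq v(k)-1}$.

Suppose that the saturation of $y$ is not a jumping curve. Then
Proposition~\ref{Prop:product} applies to a full system of coordinates on
$S$, and the morphism is an isomorphism near $y$. The cone is therefore
supported on the union of the $Q_k(E,\theta)$, where $\theta\neq0$ runs over
a space of dimension $h^1(\ad E)$. By Theorem~\ref{Thm:jumping} and
(\ref{E:pre3}), this union has dimension at most
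$$
v(k)-r(k)+2\iota(E)+O(g+1).
$$
The proposition follows from (c).
\end{proof}

Every $G$-bundle on $C$ is topologically trivial. So the continuous sections
of $E/P$ of degree $k$ can be identified with $\Map_k$.

\begin{Thm} \label{Thm:range}
There is a constant $c$, depending only on $G$, with the following property.
For every compact Riemann surface $C$ of genus $g$, every $G$-bundle $E$ on
$C$, and every $k$,
$$
H_l(\Map_k,\Hol_k(E);\znums)=0
\qquad\text{for}\quad l<\min_ia_ik_i-2\iota(E)-c(g+1).
$$
In particular, $s(k)\geq\min_ia_ik_i-c(g+1)\geq\min_ik_i-c(g+1)$.
\end{Thm}

\begin{proof}
Let $\mA$ be the Hilbert space of $\fg$-valued $(0,1)$-forms on $C$ of
Sobolev class $L^2_2$. Each $A\in\mA$ defines a holomorphic structure $E_A$
on the trivial $G$-bundle, and every $E$ arises in this way. Set
$$
\mT=\{(A,f)\in\mA\times L^2_3(C,X)\mid \deg f=k,\ \bar\partial f+A\cdot f=0\},
$$
and let $p\colon\mT\to\mA$ be the projection. Its fiber over $A$ is
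$\Hol_k(E_A)$.

The infinitesimal action $\fg\to T_xX$ is onto, and it has a right inverse
depending smoothly on $x$. So the projection of $\mT$ to the space of maps
has a continuous section and affine fibers. Hence $\mT\to\Map_k$ is a weak
homotopy equivalence.

Every $A$ is equivalent to a smooth form $A_0$ under the complex gauge group
\cite[Sec.~14]{AB}. Let $S$ be a small ball about $A_0$ in the affine space
$A_0+\{\text{harmonic forms}\}$. It parameterizes a complete holomorphic
family. Let $U$ be a small ball in a complement of $H^0(\ad E_{A_0})$ in
$L^2_3(C,\fg)$. By the inverse function theorem,
$(t,\xi)\mapsto\exp(\xi)\cdot t$ identifies $S\times U$ with a neighborhood
of $A_0$. Over this neighborhood, $p$ becomes $\mH\times U\to S\times U$.

Thus $R^lp_*\Lambda$ is locally the pullback of the $l$-th cohomology sheaf
of $\mK$. By Proposition~\ref{Prop:constant}, it is locally constant on all
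of $\mA$ for $l\leq R-2$. Since $\mA$ is contractible, the Leray spectral
sequence gives
$$
H^l(\Map_k;\Lambda)\cong H^l(\mT;\Lambda)\cong(R^lp_*\Lambda)_A
\qquad(l\leq R-2)
$$
for every $A$. Combining this with Proposition~\ref{Prop:fiber}, we see that
restriction from $\Map_k$ to $\Hol_k(E)$ is an isomorphism on cohomology in
the stated range, for every field $\Lambda$. The integral statement follows
from the universal coefficient theorem, after increasing $c$.
\end{proof}

\section{An Unstable Class} \label{S:unstable}

From now on $P=P_i$ is maximal, and we write $a=a_i$ and
$d(\beta)=d_i(\beta)$. A holomorphic curve of degree $k$ that is not
contained in a hyperplane cannot meet it in $k+1$ points. We express this
fact as the vanishing of a cohomology class.

\begin{Thm} \label{Thm:unstable}
Let $b>0$ be even, and suppose that the Hurewicz map
$\pi_{b+2}(X)\to H_{b+2}(X;\qnums)$ is not zero. Then $s(k)\leq b(k+1)$ for
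every $C$ and every $k\geq0$.
\end{Thm}

\begin{proof}
We use rational coefficients. Let $D$ be the Schubert divisor, and fix
$z_0\in C$ and $x_0\in X\smallsetminus D$. Evaluation at $z_0$ makes
$(\Map_k,\Hol_k)$ a bundle of pairs over the simply connected space $X$. Its
fiber is the pair $(\Map_k^*,\Hol_k^*)$ of maps with $f(z_0)=x_0$. By the
Serre spectral sequence, the two pairs have their first nonzero homology in
the same degree. So it is enough to find a nonzero class in
$H^{b(k+1)}(\Map_k^*)$ that vanishes on $\Hol_k^*$.

By hypothesis, there are a based map $e\colon S^{b+2}\to X$ and a Schubert
variety $Y\subset D$ of real codimension $b+2$ with $e\cdot Y\neq0$.

For $m\geq0$, let $X^{[m]}$ be the smooth variety of pairs $(N,\varphi)$,
where $N\in\Sym^mC$ and $\varphi$ is a morphism from the scheme $N$ to $X$.
Let $Y_m\subset X^{[m]}$ be the closure of the locus where $N$ is reduced and
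$\varphi(N)\subset Y$. It has real codimension $(b+2)m$. The equation of $D$
pulls back to zero on $N$ at every point of $Y_m$, because this is a closed
condition.

Let $X^{(m)}\subset\Sym^m(C\times X)$ be the space of cycles
$\sum m_z(z,x_z)$ in which the points $z$ are distinct. Let $Y^{(m)}$ be the
closed subset where every $x_z$ lies in $Y$. Taking graphs gives a continuous
map $\pi\colon X^{[m]}\to X^{(m)}$. A point of $X^{(m)}$ has a basis of
neighborhoods defined by disjoint discs about the $z$ and convex coordinate
balls about the $x_z$. The inverse image of such a neighborhood is
contractible: first contract $\varphi$ to the centers of the balls, and then
contract $N$. So $\pi$ induces an isomorphism on sheaf cohomology over every
open set. The class of $Y_m$ therefore comes from a unique class
$$
\Xi_m\in H^{(b+2)m}_{Y^{(m)}}\big(X^{(m)}\big).
$$

Restriction of maps to divisors defines a continuous map
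$\Map_k^*\times\Sym^mC\to X^{(m)}$. Pull back $\Xi_m$ and integrate over
$\Sym^mC$. This gives
$$
\xi_m\in H^{bm}(\Map_k^*).
$$

Now take $m=k+1$. For $f\in\Hol_k^*$, the divisor $f^*D$ has degree $k$ and
cannot contain $N$. So on $\Hol_k^*\times\Sym^mC$ the restriction map lifts
to $X^{[m]}\smallsetminus Y_m$. Hence $\xi_m$ vanishes on $\Hol_k^*$.

To see that $\xi_m\neq0$, choose disjoint discs $U_0,\dots,U_m$ in
$C\smallsetminus z_0$, and write $S^{b+2}=S^b\wedge S^2$. For
$t\in(S^b)^m$, define $f_t\in\Map_k^*$ as follows. On $U_0$ it is a fixed
based sphere of degree $k$. On $U_l$, for $l\geq1$, it is the sphere
$e(t_l\wedge\cdot\,)$, which has degree zero. Elsewhere it equals $x_0$.

The pullback of $\Xi_m$ to $(S^b)^m\times\Sym^mC$ has compact support in the
disjoint union of the open sets
$$
(S^b)^m\times\prod_{l=0}^m\Sym^{m_l}U_l,\qquad \sum_l m_l=m .
$$
Over each of these sets, $Y_m$ is the product of the $Y_{m_l}$, so $\Xi_m$ is
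the product of the $\Xi_{m_l}$. Its contribution to $\xi_m$ is thus the
product of a class in $H^{bm_0}(\mathrm{point})$ and classes in
$H^{bm_l}(S^b)$ for $l\geq1$. This vanishes unless $m_0=0$ and
$m_1=\dots=m_m=1$. Therefore $\xi_m$ takes the value
$\pm(e\cdot Y)^m\neq0$ on $(S^b)^m$.
\end{proof}

\section{Simply Laced Varieties of Picard Number One} \label{S:examples}

We number the simple roots as in Bourbaki, and we write $\OG(r,2n)$ for the
variety of isotropic $r$-planes (one component, if $r=n$).

\begin{Thm} \label{Thm:sharp}
Let $X$ and $a$ be as in the following table. Then, for every compact Riemann
surface of genus $g$ and every $k\geq0$,
$$
ak-c(g+1)\leq s(k)\leq a(k+1),
$$
where $c$ depends only on $X$.
$$
\begin{array}{l|c}
X & a\\ \hline
\Gr(r,n),\ 2\leq r\leq n-2 & 2\\
\OG(r,2n),\ 2\leq r\leq n-2 & 2\\
\OG(n,2n),\ n\geq4 & 4\\
\text{the quadric }\OG(1,2n),\ n\geq4 & 2n-4\\
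E_6/P_2,\ E_7/P_2 & 4\\
E_6/P_1,\ E_7/P_1,\ E_8/P_1 & 6\\
E_7/P_7 & 8\\
E_8/P_8 & 10
\end{array}
$$
\end{Thm}

\begin{proof}
In the first two rows, set $p=1$. In the other rows, $\alpha_i$ is an end of
the Dynkin diagram, and we let $p$ be the number of nodes on the path from
$\alpha_i$ to the branch node, counting both. The number in the table is
$2p$.

In every row, the Weyl group of $L$ has more basic invariants of degree
$p+1$ than that of $G$. In the first two rows, this is because $L$ has at
least two simple factors. For the quadric, the extra invariant is the
Pfaffian of $D_{n-1}$. In the remaining rows, $L$ has a basic invariant of
degree $p+1$ and $G$ has none. So
$\pi_{2p+2}(BL)\otimes\qnums\to\pi_{2p+2}(BG)\otimes\qnums$ has a nonzero
kernel. A nonzero element of the kernel lifts to $X$. Its Hurewicz image is
not zero, because $H^*(BL;\qnums)$ is a polynomial ring.
Theorem~\ref{Thm:unstable} now gives $s(k)\leq2p(k+1)$.

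By Theorem~\ref{Thm:range}, it remains to show that the number $a$ of
Definition~\ref{Def:slope} is at least $2p$. The Fano index $b_i$ exceeds
$2p$ in every row. So we must prove that
\begin{equation} \label{E:ex1}
h(\beta)\leq2p\,d(\beta)\quad\text{implies}\quad(\beta,\gamma)>0
\end{equation}
for all $\beta\in\Phi_P$ and all minimal $\gamma$.

We claim that the hypothesis of (\ref{E:ex1}) forces $d(\beta)=1$ and
$(\beta,\alpha_i)>0$. Let $\tau_t$ be the sum of the first $t$ simple roots
on the path, for $1\leq t\leq p$. Let $x_1=d(\beta),x_2,\dots,x_p$ be the
coefficients of $\beta$ along the path. Let $x_{p+1}$ be the sum of its
coefficients at the neighbors of the last node that are not on the path.
Then
$$
(\beta,\tau_t)=x_1+x_t-x_{t+1}.
$$
Suppose that the conclusion of the claim fails. Then $\beta$ is none of the
$\tau_t$. So each of these products is at most $1$, and
$x_{t+1}\geq x_t+x_1-1$. If $x_1=1$, then $(\beta,\alpha_i)\leq0$ gives
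$x_2\geq2$, and hence $h(\beta)\geq1+2p$. If $x_1\geq2$, then
$x_2\geq2x_1-1$ and $x_t\geq2x_1$ for $t\geq3$, and hence
$h(\beta)\geq2px_1+x_1-1$. In both cases $h(\beta)>2p\,d(\beta)$, which proves
the claim.

The roots of $\Phi_P$ with a given value of $d$ form one orbit of the Weyl
group of $L$. So there is one minimal root for each value. For $d=1$ it is
$\alpha_i$, and (\ref{E:ex1}) follows from the claim. This finishes the
Hermitian symmetric cases, where no other value occurs. In the other cases
there is exactly one more minimal root $\gamma$, with $d(\gamma)=2$, and we
may assume that $d(\beta)=1$ and $h(\beta)\leq2p$.

For $E_6/P_2$, $E_7/P_1$ and $E_8/P_8$, the root $\gamma$ is the highest
root, and $(\beta,\gamma)=d(\beta)=1$.

For $\OG(r,2n)$ with $2\leq r\leq n-2$, we have
$\gamma=\varepsilon_{r-1}+\varepsilon_r$. Every root with $d(\beta)=1$ and
$h(\beta)\leq2$ has the form $\varepsilon_l\pm\varepsilon_{l'}$ with
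$l\in\{r-1,r\}$ and $l'>r$. So $(\beta,\gamma)=1$.

For $E_7/P_2$ and $E_8/P_1$, the root $\gamma$ is the highest root of $E_6$
and of $E_7$ respectively. Here $(\beta,\gamma)=1$ unless $\beta$ involves
the last simple root. The support of a root is connected, so this would
require $h(\beta)\geq5$ in the first case and $h(\beta)\geq7$ in the second.
These bounds exceed $2p=4$ and $2p=6$.
\end{proof}

For the Grassmannian, the slope can be seen directly. A highest root vector
is a nilpotent endomorphism $\theta$ of rank one. It lies in $\fu_x$ exactly
when $\operatorname{im}\theta\subset x\subset\ker\theta$. These subspaces $x$
form a $\Gr(r-1,n-2)$. The maps of large degree $k$ to it have $(n-2)k+O(g+1)$
parameters, while the maps to $\Gr(r,n)$ have $nk+O(g+1)$. The difference is
the slope $2$ of Theorem~\ref{Thm:sharp}.

Outside the table, Theorem~\ref{Thm:range} still gives an explicit slope.
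For a quadric of odd dimension $n\geq3$, the only root $\beta$ occurring in
Definition~\ref{Def:slope} is $\varepsilon_1+\varepsilon_2$, and $a=n-2$. For
a Lagrangian Grassmannian, $a=1$. These slopes are odd, so
Theorem~\ref{Thm:unstable} cannot show that they are optimal, and we have not
proved that they are.

\end{document}
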